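\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The basin problem and exponential mixing for attractors with exponents bounded away from zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study irreducible attractors of smooth, strongly dissipative surface diffeomorphisms, with no restriction on the tangencies they contain. We assume a lower bound on the Lyapunov exponents of the invariant measures, which tends to zero as the dissipation grows. We prove that there is a unique SRB measure, that its basin contains Lebesgue almost every attracted point, and that it is exponentially mixing in the aperiodic case.
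\end{abstract}

\section{Introduction and statement of results}

This paper describes the statistical behaviour of almost every orbit near a surface attractor that may contain tangencies. Our hyperbolicity assumption concerns only the Lyapunov exponents of the invariant measures.

For a mixing uniformly hyperbolic attractor, the classical theory gives three conclusions (see \cite{bowen}). The unstable Jacobian has a unique equilibrium state, the Sinai-Ruelle-Bowen (SRB) measure. This measure describes Lebesgue almost every orbit in the basin of attraction. Its correlations decay exponentially.

One would like to know how much of this survives when tangencies appear but the exponents stay away from zero. Cao, Luzzatto and Rios \cite{CLR} exhibited horseshoes with this property. For these, Leplaideur and Rios \cite{LR} constructed invariant manifolds and proved that each H\"older potential has a unique equilibrium state. They use an explicit model with one orbit of tangency, and the unstable Jacobian is not among the potentials they treat.

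For attractors, the main examples are the H\'enon maps with very small Jacobian found by Benedicks and Carleson \cite{BC}. The three conclusions were obtained for them in \cite{BY1}, \cite{BV} and \cite{BY2} respectively; see also \cite{WY}. These works exclude parameters in order to build a critical set and control its recurrence. Berger \cite{Be} showed that, for an abundant class of such maps, the exponents of all invariant measures are bounded away from zero.

In dimension one, the implication also goes the other way. For topologically exact interval maps with non-flat critical points, a lower bound on the exponents implies that preimages shrink exponentially and that there is an exponentially mixing absolutely continuous measure. This is due to Nowicki and Sands \cite{NS} in the unimodal case and to Rivera-Letelier \cite{RL} in general; see \cite{PRS} for rational maps. We prove a theorem of this kind in dimension two.

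Two recent results reduce the problem to estimates. Burguet \cite{Bu} proved that almost every point with a positive exponent lies in the basin of an SRB measure. This leaves out the points without expansion, which may fill open sets \cite{CV,BB}. Buzzi, Crovisier and Sarig \cite{BCS2} derived exponential mixing from a property called strong positive recurrence. They established it for the measures of maximal entropy of $C^\infty$ surface diffeomorphisms with positive entropy, and they expect exponential mixing to fail for general SRB measures. Further cases are treated in \cite{LuY} and \cite{COSY}. Here we show that the points without expansion have zero area, and that the unstable Jacobian is strongly positively recurrent.

\subsection{Statement of the results}

Let $f$ be a $C^\infty$ diffeomorphism of a closed surface, and let $U$ be an open set with $f(\overline U)\subset U$. We assume that $\overline U$ lies in a chart, and we use the Euclidean norm and area of that chart. The attractor is $\Lambda=\bigcap_{n\ge0}f^n(U)$. Let $\lambda,J>0$ satisfy
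\begin{equation}\label{bounds}
\|Df\|\le e^{\lambda},\qquad e^{-2J}\le|\det Df|\le e^{-J}\qquad\text{on }U.
\end{equation}
All invariant measures are probabilities, and $\lambda^+(\nu)$ is the larger exponent of an ergodic measure $\nu$. Our hypothesis is that, for some $\chi>0$,
\begin{equation}\label{hyp}
\lambda^+(\nu)\ \ge\ \chi\ \ge\ 10^6\,\frac{\lambda^2}{J}\qquad\text{for every ergodic measure $\nu$ on }\Lambda .
\end{equation}

An \emph{unstable separatrix} of a periodic saddle $p$ is a component of $W^u(p)\setminus\{p\}$. We call $\Lambda$ \emph{irreducible} if all its periodic saddles are homoclinically related, and each of their unstable separatrices contains a transverse homoclinic point. This replaces topological exactness. We call $\Lambda$ \emph{aperiodic} if the periods of its saddles have greatest common divisor one.

\medskip\noindent{\bf Theorem A}
\textit{Assume that \eqref{bounds} and \eqref{hyp} hold and that $\Lambda$ is irreducible. Then there are $a,C>0$ such that, for every $n\ge1$,
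$$\Leb\{x\in U:\ \|Df^m(x)\|\le e^{an}\text{ for all }0\le m\le n\}\le Ce^{-an}.$$}

\noindent{\bf Theorem B}
\textit{Under the same assumptions, $\Lambda$ carries a unique SRB measure $\mu$, and
$$\frac1n\sum_{m=0}^{n-1}\delta_{f^m(x)}\longrightarrow\mu\qquad\text{for Lebesgue almost every }x\in U.$$
H\"older observables satisfy the almost sure invariance principle with respect to $\mu$. If $\Lambda$ is aperiodic, their correlations decay exponentially.}

\medskip
Consider, for example, a H\'enon map $(x,y)\mapsto(1-\alpha x^2+y,\beta x)$ with $0<\alpha\le2$, $0<|\beta|<1$ and a trapping disc in $[-2,2]^2$. It extends from the disc to a diffeomorphism of the sphere. The theorems apply whenever the attractor is irreducible and its ergodic measures satisfy $\lambda^+\ge5\cdot10^6/\bigl|\log|\beta|\bigr|$. Nothing is assumed about the number, order or recurrence of the tangencies.

\begin{remark}
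Some lower bound on the exponents is necessary in Theorem A. The points that follow a saddle of exponent $\lambda'$ for $n$ steps have area comparable to $e^{-\lambda'n}$, so the conclusion forces $\lambda'\ge a$. We have not optimized the constant $10^6$. We do not know whether the threshold of order $\lambda^2/J$ can be replaced by the condition $\chi>0$.
\end{remark}

\subsection{Structure of the paper}

Section \ref{s2} introduces the returns of a curve to a fixed saddle. In section \ref{s3} we show that the derivative along an arc grows slowly until its first return. This uses ideas of Yomdin \cite{Y}, in a form close to that of \cite{Bu}. In section \ref{s4} we prove that unstable arcs grow at a uniform exponential rate, since an arc that did not would produce a measure with a small exponent. There we also construct contracted curves, following \cite{BC} and \cite{CP}. Theorem A is proved in section \ref{s5} and Theorem B in section \ref{s6}.

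\section{Irreducible attractors}\label{s2}

From now on the assumptions of the theorems are in force. The letter $C$ denotes constants that depend on $f$ and on the objects already fixed, but not on the point, the interval or the time.

Since $\chi\le\lambda$, we have $J\ge10^6\lambda$. Every ergodic measure on $\Lambda$ has one positive and one negative exponent. By \eqref{bounds} and the chain rule, on $U$ we have
\begin{equation}\label{der}
\|D^sf^n\|\le C_se^{s\lambda n}\quad(s\ge1),\qquad \|(Df)^{-1}\|\le e^{\lambda+2J}.
\end{equation}
Balls of some fixed radius centred in $f(U)$ lie in $U$.

\subsection{Typical points}

We refer to \cite{BP} for Pesin theory. By Katok's closing lemma \cite{K}, $\Lambda$ contains periodic saddles, and every ergodic measure on $\Lambda$ is homoclinically related to one of them. Fix a saddle $q\in\Lambda$, with orbit $\CO$.

\begin{lemma}\label{typical}
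For every invariant measure on $\Lambda$, almost every point $x$ has the following properties.
\begin{itemize}
\item[(i)] Both components of $W^u(x)\setminus\{x\}$ meet $W^s(\CO)$ transversally, arbitrarily close to $x$ along $W^u(x)$.
\item[(ii)] A neighbourhood of $x$ in $W^u(x)$ is a $C^1$ limit of arcs of $W^u(\CO)$.
\end{itemize}
\end{lemma}

\begin{proof}
For periodic $x$, use irreducibility and the inclination lemma. Otherwise, restrict the measure to the non-periodic points of a compact Pesin block, and call the result $\nu$. By the closing lemma, each point in the support of $\nu$ is a limit of saddles of $\Lambda$ whose local invariant manifolds converge to its own. These saddles are related to $q$. Hence their local manifolds are limits of arcs of $W^s(\CO)$ and $W^u(\CO)$, which gives (ii).

A stable manifold of positive measure is periodic, and a recurrent point on it is periodic. So $\nu$ gives measure zero to each local stable manifold. Locally, it therefore projects along these manifolds to a measure without atoms on a transversal. Almost every point for such a measure is accumulated by the support from both sides. This gives (i).
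\end{proof}

We call \emph{typical} the Lyapunov regular points that have a Pesin unstable manifold and satisfy (i) and (ii).

\subsection{Graphs and returns}

Put $K=10/\chi$ and $L=e^\lambda+1$. Fix an integer $r\ge3$ with
\begin{equation}\label{r}
2^r\ge2L^{2K+1}.
\end{equation}
For a $C^r$ curve $\sigma$ and a compact interval $I$ in its domain, set
$$\|\sigma\|_I=\max_{1\le s\le r}|I|^s\sup_I|\sigma^{(s)}|.$$
We omit $I$ when it is the whole domain. We write $f^n\sigma$ for $f^n\circ\sigma$.

Choose a small chart $\psi:[-1,1]^2\to f(U)$ with $\psi(0)=q$, which sends the horizontal axis into $W^u(q)$ and the vertical axis into $W^s(q)$. Let $\CG$ be the family of curves $u\mapsto\psi(u,\varphi(u))$, $u\in[-1,1]$, where $\varphi$ and its first $r$ derivatives are bounded by $1$. The curve with $\varphi=0$ is denoted by $\gamma_0$. It parametrizes a local unstable manifold of $q$.

A \emph{return} of a curve $\gamma$ in an interval $I$ at time $n\ge1$ is an embedding $\theta:[-1,1]\to I$ such that
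$$|\theta'|\le1/2\qquad\text{and}\qquad f^n\gamma\circ\theta\in\CG.$$
Let $T(\gamma,I)\le\infty$ be the least time of such a return. For a large multiple $k_q$ of the period of $q$ and a small enough chart, the graph transform and the $C^r$ inclination lemma give two facts.
\begin{itemize}
\item[(R1)] Each $\gamma\in\CG$ has a return in $[-1/2,1/2]$ at time $k_q$. This return multiplies $\sup|\varphi|$ by at most $e^{-Jk_q}$.
\item[(R2)] Let $\sigma$ be a $C^1$ curve that meets $W^s(\CO)$ transversally at an interior parameter, and let $D>0$. There is $m$ such that every curve $\tilde\sigma$ with $\|\tilde\sigma\|\le D$ that is $C^1$ close enough to $\sigma$ has a return at time $m$.
\end{itemize}
By (R1), a return $\theta$ at time $n$ gives a return in $\theta([-1/2,1/2])$ at time $n+k_q$.

Finally, fix $\eps_0>0$ so small that, for any subset of $U$ of diameter at most $\eps_0$, the set and its first $k_q$ iterates have less than half the diameter of any curve in $\CG$.

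\section{Geometric properties of iterated curves}\label{s3}

\subsection{Stopping times}

In the formula for $(f\sigma)^{(s)}$, every term other than $Df\cdot\sigma^{(s)}$ is at least quadratic in the derivatives of $\sigma$. Hence we can fix $0<\eps<\min(1,\eps_0/2)$ such that, for curves in $U$,
\begin{equation}\label{onestep}
\|\sigma\|_I\le\eps\quad\Longrightarrow\quad\|f\sigma\|_I\le L\|\sigma\|_I .
\end{equation}
Note also that $\|\sigma\|_{I'}\le(|I'|/|I|)\|\sigma\|_I$ when $I'\subset I$, and that $\diam\sigma(I)\le\|\sigma\|_I$.

Let $\gamma:[0,1]\to U$ satisfy $\|\gamma\|\le\eps$. For a dyadic interval $I$, put
$$\tau(I)=\inf\{n:\ \|f^n\gamma\|_I>\eps\}.$$
Then $\|f^n\gamma\|_I\le L\eps$ for $n\le\tau(I)$. If $\tau(I)$ is finite, let $\sigma_I:[0,1]\to U$ be the affine reparametrization of $f^{\tau(I)}\gamma|_I$.

Given $t\in[0,1]$, let $I_0\supset I_1\supset\cdots$ be dyadic intervals containing $t$, with $|I_k|=2^{-k}$. We call $k$ the generation of $I_k$. Write $\tau_k=\tau(I_k)$ and $\tau_{-1}=0$, and let $t_k\in[0,1]$ be the position of $t$ in $I_k$. The sequence $\tau_k$ is non-decreasing. It takes each finite value at most $b$ times, where $b$ is any integer with $2^b\ge L$.

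\begin{lemma}\label{good}
If $\tau_k\le Kk$, then at least $k/2$ indices $0\le i<k$ satisfy both
\begin{itemize}
\item[(a)] $\sup|(f^{-\ell}\sigma_{I_i})'|\le4L\eps\,2^{-\ell/(2K)}$ for $0\le\ell\le\tau_i$;
\item[(b)] $\max_{1\le s<r}|\sigma_{I_i}^{(s)}(t_i)|\ge\eps L^{-2K}/6$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the indices $p\in[1,k]$ such that
$$\tau_p-\tau_h\le2K(p-h)\qquad\text{for all }-1\le h<p.$$
Working from right to left, we can cover the other indices by disjoint intervals $(h,p]$ on which this inequality fails. Their total length is at most $\tau_k/(2K)\le k/2$. So at least $k/2$ indices $p$ qualify. We show that $i=p-1$ satisfies (a) and (b).

Let $n=\tau_i-\ell$, and let $h\ge0$ be minimal with $\tau_h\ge n$. Then $\ell\le\tau_p-\tau_{h-1}\le2K(i-h+2)$. Also $\|f^n\gamma\|_{I_i}\le2^{h-i}L\eps$. These two inequalities give (a).

Let $I'$ be the half of $[0,1]$ that corresponds to $I_{i+1}$. Since $\tau_{i+1}-\tau_i\le2K$, \eqref{onestep} gives $\|\sigma_{I_i}\|_{I'}\ge\eps L^{-2K}$. If $A$ is the maximum in (b), Taylor's formula at $t_i$ gives $\|\sigma_{I_i}\|_{I'}\le3A+2^{-r}L\eps$. Now (b) follows from \eqref{r}.
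\end{proof}

\subsection{Growth before the first return}

\begin{proposition}\label{markov}
For each $D>0$ there is $C$ such that, for every $\gamma:[-1,1]\to U$ with $\|\gamma\|\le D$, every interval $I$ and every integer $0\le n\le T(\gamma,I)$,
$$\sup_I|(f^n\gamma)'|\le\frac{C\,e^{\chi n/10}}{|I|}.$$
\end{proposition}

\begin{proof}
Suppose that the inequality fails with $C=L^{2i}$ for every $i$, at a time $n_i+i$. Then $n_i\to\infty$. Restrict the $i$-th curve to a subinterval of $I$ of small fixed relative length, and reparametrize it affinely by $[0,1]$. For large $i$, this gives a curve $\gamma_i$ and a parameter $u_i$ with
$$\|\gamma_i\|\le\eps,\qquad|(f^{n_i}\gamma_i)'(u_i)|\ge e^{n_i/K},$$
and $\gamma_i$ has no return before time $n_i+i$.

Use the stopping times of $\gamma_i$ at $u_i$. Let $k_i$ be the largest $k$ with $\tau_k<n_i$. Then $e^{n_i/K}\le2^{k_i+1}L\eps$, so $k_i\ge n_i/K$ for large $i$. Thus Lemma \ref{good} applies with $k=k_i$.

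Each index $h$ that it provides defines a pair $(\sigma_{I_h},t_h)$. Give each such pair the mass $1/n_i$, and call the resulting measure $P_i$. Its total mass lies between $1/(2K)$ and $b$. The pairs lie in a fixed compact subset of $C^{r-1}\times[0,1]$. The image of $P_i$ under $(\sigma,s)\mapsto\sigma(s)$ is at most
$$\frac b{n_i}\sum_{m<n_i}\delta_{f^m\gamma_i(u_i)}.$$
Along a subsequence, $P_i$ converges to a nonzero measure $P$, whose image is at most $b$ times an invariant measure on $\Lambda$.

For each $\ell$, at most $b\ell$ of the indices have $\tau_h<\ell$. Hence $P$-almost every pair satisfies (b), and satisfies (a) for all $\ell\ge0$. Choose such a pair $(\sigma,s)$ in the support of $P$, with $x=\sigma(s)$ typical.

By (a), $\sigma$ takes its values in $W^u(x)$. By (b), $\sigma'$ does not vanish on a punctured neighbourhood of $s$ in $[0,1]$. So $\sigma$ maps some open interval diffeomorphically onto an arc of $W^u(x)$ that ends at $x$. By Lemma \ref{typical}(i), $\sigma$ meets $W^s(\CO)$ transversally at an interior parameter.

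The curve $\sigma$ is a $C^1$ limit of curves $\sigma_{I_h}$ coming from the $\gamma_i$, and these are bounded in $C^r$. By (R2), infinitely many $\gamma_i$ have a return before time $n_i+m$, with $m$ independent of $i$. This is a contradiction.
\end{proof}

\subsection{Standard intervals}

Given $\rho>0$, we call a dyadic interval $I$ \emph{standard} for $\gamma$ if there is a time $m<\tau(I)$ such that $|I|\,|(f^m\gamma)'|\ge\rho$ on $I$.

\begin{lemma}\label{standard}
There are $\rho,a_0,C>0$ and $j_0\ge1$, depending only on $f$ and the constants fixed above, with the following property. Suppose that $\|\gamma\|\le\eps$ and that $\tau(I)\le Kk$ for every dyadic $I$ of generation $k$. Then the points lying in no standard interval of generation between $k/4$ and $k+j_0$ have measure at most $Ce^{-a_0k}$.
\end{lemma}

\begin{proof}
By compactness, there is $\eta>0$ such that $\|\sigma\|\le L\eps$ and condition (b) of Lemma \ref{good} imply $\sup|\sigma'|\ge\eta$. Call $I$ \emph{large} if $\tau(I)<\infty$ and $\sup|\sigma_I'|\ge\eta$. Choose $j_0\ge b$ with $2^{-j_0}L\eps\le\eta/2$, and put $\rho=2^{-j_0}\eta/2$. Since $|\sigma_I''|\le L\eps$, every large interval contains a standard interval $j_0$ generations below it.

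By Lemma \ref{good}, each point lies in at least $k/4-1$ large intervals with generation in $[k/4,k)$. At least $p=(k/4-1)/j_0$ of these generations belong to one class modulo $j_0$. Within a fixed class, each successive large interval loses the fraction $2^{-j_0}$ of its points to a standard interval. So the measure in question is at most $j_0(1-2^{-j_0})^p$.
\end{proof}

We keep this value of $\rho$ from now on.

\section{Invariant manifolds and their growth}\label{s4}

\subsection{The unstable manifold of $q$}

\begin{proposition}\label{shrink}
There is $C$ such that, for every interval $I\subset[-1,1]$ and every $n\ge0$,
$$\diam f^n\gamma_0(I)\le\eps_0\quad\Longrightarrow\quad|I|\le Ce^{-\chi n/2}.$$
\end{proposition}

\begin{proof}
Suppose that $n$ is large, that $\diam f^n\gamma_0(I)\le\eps_0$ and that $|I|\ge e^{-\chi n/2}$. We claim that every $\gamma\in\CG$ has a return $\theta$, at some time $T\in[n,2n]$, with
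\begin{equation}\label{slow}
2\le|\theta'|^{-1}\le e^{0.8\chi T}.
\end{equation}

Let $j$ be the least multiple of $k_q$ with $j\ge2\lambda n/J$. Iterating (R1) gives a return $\theta_1$ of $\gamma$ at time $j$, whose graph is within $Ce^{-2\lambda n}$ of $\gamma_0$. Put $I'=\theta_1(I)$. By \eqref{hyp},
$$|I'|\ge C^{-1}e^{-\lambda j}|I|\ge C^{-1}e^{-0.6\chi n}.$$
The first $n+k_q$ iterates of this graph stay within $Ce^{-\lambda n}$ of those of $\gamma_0$. By the choice of $\eps_0$, there is no return in $I'$ at the times $j+n,\dots,j+n+k_q$. An earlier return would produce one at such a time, by (R1). Hence $T(\gamma,I')>j+n$. On the other hand, $T(\gamma,[-1,1])\le k_q$.

We now enlarge $I'$. There is $\eta=\eta(n)>0$ such that, for every return $\theta$ of $\gamma$ at a time at most $j+n$, the interval $\theta([-1/2,1/2])$ is at distance more than $\eta$ from $\theta(\pm1)$. Pass from $I'$ to $[-1,1]$ through a finite increasing chain of intervals, moving the endpoints by less than $\eta$ at each step. Let $I''$ be the last one with $T(\gamma,I'')>j+n$. The next interval contains a return $\theta$ at a time at most $j+n$, so $I''$ contains $\theta([-1/2,1/2])$. By (R1), the time $T=T(\gamma,I'')$ satisfies
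$$j+n<T\le j+n+k_q .$$
For the corresponding return, Proposition \ref{markov} gives $|\theta'|^{-1}\le Ce^{\chi T/10}/|I'|$. This proves \eqref{slow}.

Apply the claim to $\gamma_0$, then to the graph obtained, and so on. The returns define nested intervals, which shrink to a parameter $t$. Let $v=\gamma_0'(t)$. The speeds of the curves in $\CG$ are bounded above and below. Therefore, with $C$ depending on $n$,
$$C^{-1}2^{m/(2n)}\le\frac{|Df^{\ell+m}v|}{|Df^\ell v|}\le Ce^{0.8\chi m}\qquad\text{for all }\ell,m\ge0.$$
The same bounds hold on the $\omega$-limit set of the direction of $v$ in the projective tangent bundle. An ergodic measure on that set projects to an ergodic measure on $\Lambda$ with an exponent in $(0,0.8\chi]$. This contradicts \eqref{hyp}.
\end{proof}

\begin{cor}\label{ldcurve}
There are $0<a_1<J$ and $C$ such that, for all $n$,
$$\Leb\{t\in[-1,1]:\ \max_{m\le n}|(f^m\gamma_0)'(t)|\le e^{a_1n}\}\le Ce^{-a_1n}.$$
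\end{cor}

\begin{proof}
Cut $\gamma_0$ into finitely many curves of norm at most $\eps$. For each of them, Proposition \ref{shrink} gives $\tau(I)\le Kk$ for all intervals of large generation $k$. Apply Lemma \ref{standard} with $k=\lfloor n/K\rfloor-j_0$. On the standard intervals it provides, the derivative is at least $\rho2^{k/4}$ at some time $m\le n$.
\end{proof}

\subsection{Contracted curves}

Put $c=J/10$. Let $s_1\ge s_2$ be the singular values of $Df^m(z)$. When they differ, let $e_m(z)$ be the most contracted direction. Define
$$G_n=\{z\in f(U):\ \|Df^m(z)\|\ge\tfrac12e^{-cm}\text{ for }0\le m\le n\}.$$

\begin{lemma}\label{stable}
There are $r_0,m_0,C$ such that, for $n\ge m_0$ and $z\in G_n$, the integral curve $S_n(z)$ of $e_n$ through $z$ extends for length $r_0$ on both sides of $z$. At each of its points $z'$, and for $m_0\le m\le n$,
\begin{equation}\label{field}
|\nabla e_m|\le C,\qquad\angle(e_n,e_m)\le Ce^{-0.8Jm},\qquad\|Df^m|_{e_n}\|\le Ce^{-Jm/2}.
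\end{equation}
Moreover, for $0\le m\le n$,
\begin{equation}\label{compare}
\tfrac12\le\frac{\|Df^m(z')\|}{\|Df^m(z)\|}\le2,\qquad|f^m(z')-f^m(z)|\le Ce^{-Jm/2}.
\end{equation}
\end{lemma}

\begin{proof}
We work in the open set $\Omega\subset U$ where $\|Df^m\|>e^{-cm}/8$ for all $m\le n$. There,
$$\omega:=s_2/s_1=|\det Df^m|/s_1^2\le64e^{-0.8Jm}.$$
This is small for $m\ge m_0$, if $m_0$ is large. Choose unit vectors with $Df^me_m=s_2w_2$ and $Df^me_m^\perp=s_1w_1$, and put $Q=Df(f^mz)$. The angle $\phi_m$ between $e_m$ and $e_{m+1}$ satisfies
$$\tan2\phi_m=\pm\frac{2\omega\langle Qw_1,Qw_2\rangle}{|Qw_1|^2-\omega^2|Qw_2|^2}.$$
By \eqref{der}, the gradients of $\log s_1$, $w_1$ and $w_2$ are at most $C\|D^2f^m\|/s_1\le Ce^{(2\lambda+c)m}$. The gradients of $Q$ and of $\log|\det Df^m|$ are at most $Ce^{\lambda m}$. Hence
$$|\phi_m|\le Ce^{-0.8Jm},\qquad|\nabla\phi_m|\le Ce^{-0.6Jm}.$$
Summing over $m$ gives the first two bounds in \eqref{field}. The third follows from $\|Df^m|_{e_n}\|\le s_2+s_1\angle(e_n,e_m)$.

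Next, write $e=e_m$ and differentiate the identity $Df^me=s_2w_2$ in the direction $e^\perp$. Since second derivatives are symmetric,
$$\partial_es_1=\langle w_1,D^2f^m(e,e^\perp)\rangle
=\langle w_1,\ \partial_{e^\perp}(s_2w_2)-Df^m\,\partial_{e^\perp}e\rangle .$$
Thus $|\partial_e\log s_1|\le|\nabla e|+C\omega e^{(2\lambda+c)m}\le C$. Replacing $e_m$ by $e_n$ changes this derivative by at most $Ce^{(2\lambda+c-0.8J)m}$. So $\log\|Df^m\|$ has bounded derivative along $e_n$, uniformly in $m_0\le m\le n$. For $m<m_0$ it is Lipschitz in any case.

If $r_0$ is small, the first part of \eqref{compare} therefore holds as long as the curve stays in $\Omega$, and it prevents the curve from leaving $\Omega$. The second part follows by integrating the last bound in \eqref{field}.
\end{proof}

\begin{remark}\label{flow}
By the first bound in \eqref{field}, the flow of $e_n$ along these curves has derivative and inverse derivative bounded independently of $n$. Also, the last two bounds in \eqref{field} hold at any point where $\|Df^m\|\ge e^{-cm}/D$ for all $m\le n$, with $m_0$ and $C$ depending on $D$.
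\end{remark}

We now show that these curves reach $W^u(\CO)$. Define
$$G'_n=\{z\in f(U):\ \|Df^m(z)\|\ge e^{-cm/2}\text{ for }0\le m\le n\}.$$

\begin{proposition}\label{cross}
There is $N\ge m_0$ such that, for $n\ge2N$ and $z\in G'_n$, there are $0\le j,j'\le N$ with the following properties.
\begin{itemize}
\item[(i)] $\|Df^m(f^jz)\|\ge e^{-cm}$ for $0\le m\le n-j$.
\item[(ii)] The middle half of $S_{n-j}(f^jz)$ crosses $f^{j'}\gamma_0([-1/2,1/2])$ at an angle of at least $1/N$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that for each large $N$ there is a counterexample $(z_N,n_N)$. The function $g(m)=\log\|Df^m(z_N)\|+cm$ satisfies
$$g(0)=0,\qquad g(m)\ge cm/2,\qquad g(m+1)\le g(m)+\lambda+c .$$
For $y\in[0,cN/4)$, let $j$ be the last time in $[0,n_N]$ with $g(j)\le y$. Then $j<N/2$ and $g(j)>y-\lambda-c$. Also $g(m)\ge g(j)$ for $j\le m\le n_N$, which implies (i). As $y$ varies, we obtain at least $N/5$ such times $j$.

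Give each of the corresponding points $f^j(z_N)$ the mass $1/N$, and pass to a limit. We get a nonzero measure that is bounded by an invariant measure on $\Lambda$. So there is a typical point $x$ which is a limit of points $f^j(z_N)$ satisfying (i), with $n_N-j\to\infty$.

By \eqref{field}, a subsequence of their contracted curves converges in $C^1$ to a curve through $x$. Its tangent at $x$ is $\lim_me_m(x)=E^s(x)$, so it crosses $W^u(x)$ transversally at $x$. By Lemma \ref{typical}(ii), it crosses a compact arc of $W^u(\CO)$ transversally, as near to $x$ as we wish. That arc lies in $f^{j'}\gamma_0([-1/2,1/2])$ for some $j'$. Hence (ii) holds for large $N$ in the subsequence, a contradiction.
\end{proof}

\subsection{The other unstable curves}

For $\rho'>0$, let $\CS(\rho')$ be the family of $C^r$ curves $\sigma:[0,1]\to\Lambda$ such that
$$|\sigma'|\ge\rho'\qquad\text{and}\qquad\|f^{-m}\sigma\|\le\eps\ \text{ for all }m\ge0.$$

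\begin{proposition}\label{shrink2}
For each $\rho'>0$ there is $C$ such that, for $\sigma\in\CS(\rho')$, every interval $I$ and every $n\ge0$,
$$\diam f^n\sigma(I)\le\eps_0/2\quad\Longrightarrow\quad|I|\le Ce^{-\chi n/4}.$$
\end{proposition}

\begin{proof}
We may take $n$ large. Let $m=\lceil3\lambda n/J\rceil$ and $t\in I$. Choose an integer $h\in[0,2m]$ that minimizes
$$\log|(f^{-h}\sigma)'(t)|-3\lambda h.$$
This quantity is at least $\log\rho'-4\lambda h$, and at $2m$ it is at most $-6\lambda m$. Hence $h\ge m$. By minimality, the unit tangent vector $v$ of $f^{-h}\sigma$ at $t$ satisfies
\begin{equation}\label{vgood}
|Df^iv|\ge e^{-3\lambda i}\qquad(0\le i\le h).
\end{equation}
So $f^{-h}\sigma(t)\in G'_h$. Let $j,j'$ be given by Proposition \ref{cross}. Let $I'\subset I$ be an interval containing $t$, of length $\min(|I|,e^{-12\lambda m})$, and put $\tilde\sigma=f^{j-h}\sigma|_{I'}$.

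For $i\le h-j$, the norm $\|Df^i\|$ at $\tilde\sigma(t)$ is at least $C^{-1}e^{-6\lambda m}$, by \eqref{vgood}. By \eqref{der}, it varies along $\tilde\sigma$ by at most $Ce^{-8\lambda m}$. Together with Proposition \ref{cross}(i), this shows that $\tilde\sigma$ lies in $G_{h-j}$.

Comparing \eqref{vgood} with the last bound in \eqref{field}, at one fixed large time, shows that the angle between $\tilde\sigma'(t)$ and $e_{h-j}$ is bounded below. The same holds on all of $I'$, because $|\tilde\sigma'|\ge\rho'e^{-2\lambda m}$ and $|\tilde\sigma''|\le\eps$. By Remark \ref{flow}, the contracted curves therefore carry $\tilde\sigma(I')$ onto an arc $f^{j'}\gamma_0(I'')$ with
$$|I''|\ge C^{-1}e^{-2\lambda m}|I'|.$$
By \eqref{compare}, after $h-j$ iterates this arc is within $Ce^{-Jm/2}$ of $\sigma(I')$. After $n$ more iterates, it is within $Ce^{-\lambda n/2}$ of $f^n\sigma(I')$, so its diameter is at most $\eps_0$. Proposition \ref{shrink} now gives
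$$\min(|I|,e^{-12\lambda m})\le Ce^{2\lambda m-\chi n/2}.$$
By \eqref{hyp}, $14\lambda m<\chi n/4$ for large $n$. So the minimum is $|I|$, and the result follows.
\end{proof}

\section{The basin problem}\label{s5}

Corollary \ref{ldcurve} can be transferred along contracted curves to the points of $G'_n$. The difficulty lies with the orbits on which the derivative becomes very small in all directions, since Lemma \ref{stable} does not apply to them. We first show that every orbit approaches $W^u(\CO)$ quickly.

\subsection{Distance to the unstable manifold}

For $x\in U$, let $d_n$ be the distance from $f^n(x)$ to $\bigcup_{0\le i\le n+N}f^i\gamma_0([-1,1])$.

\begin{lemma}\label{distance}
There is $C$ such that $d_n\le Ce^{-Jn/50}$ for all $x\in U$ and $n\ge0$.
\end{lemma}

\begin{proof}
Set $n_0=1$ and $n_{i+1}=n_i+\ell_i$, where $\ell_i\le\infty$ is the first $\ell\ge1$ with
$$\|Df^\ell(f^{n_i}x)\|<e^{-c\ell/2}.$$
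By Proposition \ref{cross} and \eqref{compare}, there is $C_0$ such that
\begin{equation}\label{d1}
d_{n_i+m}\le C_0e^{-Jm/2}\qquad\text{for }2N<m\le\ell_i.
\end{equation}
If $\ell_i<\infty$ and $d_{n_i}\le u$ with $u$ small, Taylor's formula gives, after increasing $C_0$,
\begin{equation}\label{d2}
d_{n_{i+1}}\le u\,(e^{-c\ell_i/2}+C_0e^{2\lambda\ell_i}u).
\end{equation}
We claim that there is $u_0>0$ such that
\begin{equation}\label{d3}
d_{n_i}\le u\le u_0\quad\Longrightarrow\quad d_{n_{i+1}}\le u\,e^{-c\ell_i/4}.
\end{equation}
If $C_0e^{2\lambda\ell_i}u\le e^{-c\ell_i/4}-e^{-c\ell_i/2}$, this follows from \eqref{d2}. Otherwise $u\ge C^{-1}e^{-(2\lambda+c/4)\ell_i}$. Then $\ell_i$ is large when $u_0$ is small, and the claim follows from \eqref{d1}.

Choose $\ell_*>2N$ such that $C_0e^{-J\ell/2}\le u_0e^{-c\ell/4}$ for all $\ell\ge\ell_*$. There is $n_*$, independent of $x$, such that $\ell_i\ge\ell_*$ for some $i$ with $n_i\le n_*$. Indeed, otherwise there would be arbitrarily long orbit segments on which all $\ell_i<\ell_*$. They would give an ergodic measure with $\lambda^+\le-c/2$.

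Starting from this index, \eqref{d1} and \eqref{d3} give $d_{n_i}\le Ce^{-Jn_i/40}$ for all finite $n_i$. Finally let $n=n_i+m$ be large, with $0\le m<\ell_i$. If $m\ge n/20$, use \eqref{d1}. If $m<n/20$, use $d_n\le Ce^{\lambda m}d_{n_i}$.
\end{proof}

\subsection{Strong contraction is unlikely}

We use the Remez inequality in the form of Brudnyi and Ganzburg \cite{BG}. If $P$ is a polynomial of degree at most $s$, $Q$ is a square and $E\subset Q$ has positive area, then
$$\sup_Q|P|\le\Bigl(\frac{8\Leb Q}{\Leb E}\Bigr)^s\sup_E|P|.$$

\begin{proposition}\label{deep}
For large $n$, the set $E_n=\{x\in f(U):\|Df^n(x)\|\le e^{-Jn/20}\}$ has area at most $e^{-\lambda n}$.
\end{proposition}

\begin{proof}
Suppose that $n$ is large and that $\Leb E_n>e^{-\lambda n}$.

\medskip\noindent{\bf Step 1 -} \emph{A small square is strongly contracted.}
There is a square $Q\subset U$ of side $e^{-3\lambda n}$ in which $E_n$ has density at least $C^{-1}e^{-\lambda n}$. Let $s=\lfloor J/(40\lambda)\rfloor$. By \eqref{der}, each entry of $Df^n$ differs on $Q$ from a polynomial of degree $s-1$ by at most $Ce^{(1-2s)\lambda n}$. The Remez inequality gives
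$$\sup_Q\|Df^n\|\le Ce^{(s-1)\lambda n}\bigl(e^{-Jn/20}+e^{(1-2s)\lambda n}\bigr)\le Ce^{(\lambda-J/40)n}.$$
Hence $\diam f^n(Q)\le e^{-Jn/40}$.

\medskip\noindent{\bf Step 2 -} \emph{At a later time, a much larger ball is contracted.}
Put $j=\lceil150\lambda n/J\rceil$ and $F=f^{n-j}$. Let $z$ be the image of the centre of $Q$ under $f^j$. By \eqref{der}, $f^j(Q)$ contains the ball $B(z,u)$, where $u=e^{-305\lambda n}$.

Let $p=\lceil6\lambda/\chi\rceil+2$, so that $p\le9\lambda/\chi$. Let $P$ be the Taylor polynomial of $F-F(z)$ at $z$, of degree $p-1$. By Step 1 and \eqref{der},
$$\sup_{B(z,u)}|P|\le e^{-Jn/40}+C(ue^{\lambda n})^p.$$
Put $R=e^{-2\lambda n}$. The supremum of $|P|$ on $B(z,R)$ is at most $C(R/u)^p$ times its supremum on $B(z,u)$. Adding the Taylor remainder, we get
$$\diam F(B(z,R))\le C\bigl(e^{303p\lambda n-Jn/40}+e^{-p\lambda n}\bigr)\le Ce^{-p\lambda n}.$$
The last inequality holds because $304p\lambda\le2736\lambda^2/\chi\le J/40$, by \eqref{hyp}.

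\medskip\noindent{\bf Step 3 -} \emph{This ball contains an arc of $W^u(\CO)$.}
By Lemma \ref{distance}, some point $f^i\gamma_0(t)$ with $i\le j+N$ is within $Ce^{-3\lambda n}$ of $z$. Let $I\subset[-1,1]$ be an interval of length $e^{-3\lambda n}$ containing $t$. Since $j\le n/2$, we have $f^i\gamma_0(I)\subset B(z,R)$.

By Step 2, the image of this arc under $f^{(p-1)n}\circ F$ has diameter at most $Ce^{-\lambda n}<\eps_0$. Proposition \ref{shrink} gives
$$e^{-3\lambda n}\le Ce^{-\chi(p-1)n/2}.$$
This is false for large $n$, since $\chi(p-1)/2\ge3\lambda+\chi/2$.
\end{proof}

\subsection{Proof of Theorem A}

It is enough to consider points of $f(U)$ and large $n$. Let $a_1$ be given by Corollary \ref{ldcurve}, and put $\vartheta=a_1/(20J)$. Let
$$Z_n=\{x\in f(U):\ \max_{m\le n}\|Df^m(x)\|\le e^{a_1n/8}\}.$$
By Proposition \ref{deep}, the union of the sets $E_m$ with $\vartheta n\le m\le n$ has area at most $Ce^{-\lambda\vartheta n}$. Take $x\in Z_n$ outside this union.

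The function $m\mapsto\log\|Df^m(x)\|+cm/2$ vanishes at $0$ and is positive on $[\vartheta n,n]$. So it attains its minimum over $[0,n]$ at some $i<\vartheta n$. Then $z=f^i(x)$ belongs to $G'_{n-i}$. By \eqref{der},
$$\max_{m\le n-i}\|Df^m(z)\|\le e^{a_1n/8+3J\vartheta n}\le e^{0.3a_1n}.$$
By Proposition \ref{cross}, there are $j,j'\le N$ such that $S_{n-i-j}(f^jz)$ contains a point $f^{j'}\gamma_0(t)$. By \eqref{compare},
$$\max_{m\le n/2}|(f^m\gamma_0)'(t)|\le Ce^{0.3a_1n}.$$
Corollary \ref{ldcurve} shows that such parameters $t$ have measure at most $Ce^{-a_1n/2}$.

Fix $i,j,j'$. The points $f^jz$ are obtained from these parameters by following the field $e_{n-i-j}$ for a time at most $r_0$. By Remark \ref{flow} and the area formula, they fill an area at most $Ce^{-a_1n/2}$. Pulling back by $f^{i+j}$ multiplies the area by at most $Ce^{2J\vartheta n}=Ce^{a_1n/10}$. Summing over $i,j,j'$, we obtain
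$$\Leb Z_n\le Ce^{-\lambda\vartheta n}+Cne^{-0.4a_1n}.$$
This proves Theorem A for any small enough $a>0$. \qed

\section{Returns and equilibrium states}\label{s6}

For an ergodic measure $\nu$ on $\Lambda$, let
$$\mathcal P(\nu)=h_\nu(f)-\lambda^+(\nu).$$
This is its pressure for the potential $-\log\|Df|_{E^u}\|$. By Ruelle's inequality, $\mathcal P(\nu)\le0$. Equality holds exactly when $\nu$ is an SRB measure \cite{LY}.

\subsection{Weak expansion costs pressure}

Put $a_2=(\log2)/(2K)$. For $H\ge1$, let $B_H$ be the set of typical points with $\|Df^H|_{E^u}\|<e^{a_2H}$.

\begin{proposition}\label{cost}
There are $a_3>0$ and numbers $\omega_H\to0$ such that, for every large $H$ and every ergodic measure $\nu$ on $\Lambda$,
$$\mathcal P(\nu)\le\omega_H-a_3\,\nu(B_H).$$
\end{proposition}

\begin{proof}
{\bf Step 1 -} \emph{A renewal process.}
Let $\sigma\in\CS(\rho')$. By Proposition \ref{shrink2}, its stopping times satisfy $\tau(I)\le Kk$ for all generations $k\ge k_1$, where $k_1$ depends only on $\rho'$. We also require $2^{k_1}\rho>1$.

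By Lemma \ref{standard}, almost every $t$ lies in a first standard interval $I$ of generation $k\ge k_1$. Let $m$ be the least time attached to $I$ by the definition. Then $1\le m\le Kk$. The affine reparametrization of $f^m\sigma|_I$ belongs to $\CS(\rho)$, so we can repeat the construction with it.

This defines, for almost every $t$, renewal times $0=m_0<m_1<m_2<\cdots$. Put $\Delta_i=m_{i+1}-m_i$. For Lebesgue measure on $[0,1]$, Lemma \ref{standard} gives
\begin{equation}\label{tail}
\Leb(\Delta_i>s\mid\text{the first $i$ renewals})\le Ce^{-8a_3s}
\end{equation}
for some $a_3>0$ depending only on $f$. The constant $C$ depends on $\rho'$ only when $i=0$. Each renewal of generation $k$ takes a time at most $Kk$, and it divides the parameter interval by $2^k$. Therefore
\begin{equation}\label{expand}
|(f^{m_{i'}}\sigma)'(t)|\ge\rho\,e^{2a_2(m_{i'}-m_i)}\,|(f^{m_i}\sigma)'(t)|\qquad(i<i').
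\end{equation}

\medskip\noindent{\bf Step 2 -} \emph{A large deviation bound.}
Call a time $\ell$ \emph{weak} for $t$ if
$$|(f^{\ell+H}\sigma)'(t)|<2e^{a_2H}|(f^\ell\sigma)'(t)|.$$
Fix $\vartheta>0$ small compared with $a_2/J$, and take $H$ large. If there are renewals in both $[\ell,\ell+\vartheta H]$ and $[\ell+H-\vartheta H,\ell+H]$, then $\ell$ is not weak, by \eqref{expand} and \eqref{der}. So, for each weak $\ell$, either $\ell$ or $\ell+H$ lies between two consecutive renewals more than $\vartheta H$ apart. Hence the number of weak times $\ell<n$ is at most
$$4\sum_{i=0}^{n+H}\Delta_i\,\mathbf 1_{\{\Delta_i>\vartheta H\}}.$$
By \eqref{tail}, the conditional expectation of $\exp(4a_3\Delta_i\mathbf 1_{\{\Delta_i>\vartheta H\}})$ is finite for $i=0$. For $i\ge1$ it is at most $e^{\omega_H}$, where $\omega_H\to0$ independently of $\sigma$. Markov's inequality gives, for each $\beta\ge0$,
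\begin{equation}\label{ld}
\Leb\{t:\text{ at least $\beta n$ times $\ell<n$ are weak}\}\le C(\rho',H)\,e^{(\omega_H-a_3\beta)n}.
\end{equation}

\medskip\noindent{\bf Step 3 -} \emph{Comparison with $\nu$.}
For $\nu$-almost every $x$, a small enough arc of $W^u(x)$ around $x$ is parametrized by a curve $\sigma\in\CS(\rho')$, for some $\rho'>0$. This is part of the $C^r$ unstable manifold theorem. By \cite{LY}, the conditional measure of $\nu$ on this arc has pointwise dimension $h_\nu(f)/\lambda^+(\nu)$.

Fix $\eta>0$ and put $u_n=e^{-(\lambda^+(\nu)+\eta)n}$. Choose a set $Y$ of parameters, of positive conditional measure, that is mapped into a Pesin block with tempering rate much smaller than $\eta$. We choose it so that the pointwise dimension and the frequency of visits to $B_H$ converge uniformly on $Y$.

If $t\in Y$ and $|t'-t|\le u_n$, then the points $f^\ell\sigma(t)$ and $f^\ell\sigma(t')$ lie on a common local unstable manifold for all $\ell\le n+H$. These points, and the tangent directions at them, are exponentially close in $n$. So, for large $n$, every visit of the orbit of $\sigma(t)$ to $B_H$ before time $n$ is a weak time for $t'$. Each point of the $u_n$-neighbourhood of $Y$ thus has at least $(\nu(B_H)-\eta)n$ weak times.

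By the dimension estimate, this neighbourhood has length at least
$$C^{-1}u_n^{\,1-h_\nu(f)/\lambda^+(\nu)+\eta}.$$
Compare this with \eqref{ld}, and let first $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem B}

We use two results from the literature. The first is due to Burguet \cite[Corollary 1]{Bu}. For a $C^\infty$ diffeomorphism of a closed surface, Lebesgue almost every point with $\limsup\frac1n\log\|Df^n(x)\|>0$ lies in the basin of an ergodic SRB measure.

The second is due to Buzzi, Crovisier and Sarig \cite[Theorem G]{BCS2}. A \emph{$(\chi_0,\xi)$-Pesin block} is a set of points $x$ along whose orbits the tangent space splits as $E^s\oplus E^u$, with
\begin{equation}\label{block}
\max\bigl(\|Df^k|_{E^s(f^nx)}\|,\ \|Df^{-k}|_{E^u(f^nx)}\|\bigr)\le De^{-\chi_0k+\xi|n|}
\end{equation}
for all $n\in\mathbb Z$ and $k\ge0$, where $D$ does not depend on $x$. Let $X$ be a Borel homoclinic class. The potential $-\log\|Df|_{E^u}\|$ is \emph{strongly positively recurrent} on $X$ if there is $\chi_0>0$ with the following property. For each $\xi>0$, some Borel $(\chi_0,\xi)$-Pesin block has measure bounded below for all ergodic measures on $X$ whose pressure is close enough to the supremum. In that case the potential has a unique equilibrium state on $X$. H\"older observables satisfy the almost sure invariance principle for it, and their correlations decay exponentially if $X$ has period one.

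By Theorem A and the Borel-Cantelli lemma, almost every $x\in U$ satisfies $\limsup\frac1n\log\|Df^n(x)\|\ge a$. So almost every point of $U$ lies in the basin of an ergodic SRB measure, which must be supported in $\Lambda$. In particular $\sup\mathcal P=0$.

Let $X$ be the Borel homoclinic class of $q$. By irreducibility, the ergodic measures on $X$ are exactly those on $\Lambda$; see \cite{BCS1} for the homoclinic relation between measures. The equilibrium states on $X$ are thus the SRB measures on $\Lambda$. All the assertions of Theorem B now follow once we prove strong positive recurrence.

Put $\chi_0=a_2/2$ and fix $\xi>0$. Let $\beta>0$ be small, to be chosen below. By Proposition \ref{cost}, there is $H$ such that
$$\mathcal P(\nu)>-a_3\beta/2\quad\Longrightarrow\quad\nu(B_H)\le\beta.$$
Let $\nu$ be such a measure. Fix $\vartheta_1>0$ with $(1-\vartheta_1)a_2-\vartheta_1(\lambda+2J)\ge\chi_0$. Let $A$ be the set of typical points $x$ such that, for every $k\ge1$, each of the two sequences
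$$(f^{iH}x)_{0\le i<k}\qquad\text{and}\qquad(f^{-iH}x)_{1\le i\le k}$$
has at most $\vartheta_1k$ terms in $B_H$. The maximal ergodic inequality gives $\nu(A)\ge1-2\beta/\vartheta_1$. On $A$, for all $k\ge0$,
$$\|Df^{-k}|_{E^u}\|\le C_He^{-\chi_0k},\qquad\|Df^k|_{E^u}\|\ge C_H^{-1}e^{\chi_0k}.$$
The second bound and Remark \ref{flow} give $\|Df^k|_{E^s}\|\le C'_He^{-Jk/2}$, since $E^s=\lim_me_m$.

Choose $0<\vartheta_2<1$ with $2(\lambda+2J)\vartheta_2\le\xi$. Let $A'$ be the set of typical points $x$ such that every orbit segment starting or ending at $x$ spends at most the fraction $\vartheta_2$ of its time outside $A$. A second use of the maximal inequality gives
$$\nu(A')\ge1-\frac{4\beta}{\vartheta_1\vartheta_2}.$$
This exceeds $1/2$ if $\beta$ is small enough.

For $x\in A'$ and $n\in\mathbb Z$, the point $f^n(x)$ is at most $\vartheta_2(|n|+1)$ iterates away from a point of $A$. By \eqref{der}, each of these iterates multiplies the constants in the bounds above by at most $e^{2(\lambda+2J)}$. Hence $A'$ satisfies \eqref{block}, and it does not depend on $\nu$. This proves strong positive recurrence and completes the proof of Theorem B. \qed

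\begin{thebibliography}{99}
\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge Univ. Press, 2007.
\bibitem{BC} M. Benedicks and L. Carleson, The dynamics of the H\'enon map, \emph{Ann. of Math.} 133 (1991).
\bibitem{BV} M. Benedicks and M. Viana, Solution of the basin problem for H\'enon-like attractors, \emph{Invent. Math.} 143 (2001).
\bibitem{BY1} M. Benedicks and L.-S. Young, Sinai-Bowen-Ruelle measures for certain H\'enon maps, \emph{Invent. Math.} 112 (1993).
\bibitem{BY2} M. Benedicks and L.-S. Young, Markov extensions and decay of correlations for certain H\'enon maps, \emph{Ast\'erisque} 261 (2000).
\bibitem{Be} P. Berger, Properties of the maximal entropy measure and geometry of H\'enon attractors, arXiv:1202.2822.
\bibitem{BB} P. Berger and S. Biebler, Emergence of wandering stable components, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
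\bibitem{BG} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973).
\bibitem{Bu} D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, \emph{Invent. Math.} 235 (2024); arXiv:2111.06651.
\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022).
\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.
\bibitem{CLR} Y. Cao, S. Luzzatto and I. Rios, Some non-hyperbolic systems with strictly non-zero Lyapunov exponents for all invariant measures: horseshoes with internal tangencies, \emph{Discrete Contin. Dyn. Syst.} 15 (2006).
\bibitem{COSY} P. Carrasco, D. Obata, R. Saghin and J. Yang, Expanding on average diffeomorphisms, arXiv:2610.25559.
\bibitem{CV} E. Colli and E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, \emph{Ergodic Theory Dynam. Systems} 21 (2001).
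\bibitem{CP} S. Crovisier and E. Pujals, Strongly dissipative surface diffeomorphisms, \emph{Comment. Math. Helv.} 93 (2018).
\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, II, \emph{Ann. of Math.} 122 (1985).
\bibitem{LR} R. Leplaideur and I. Rios, Invariant manifolds and equilibrium states for non-uniformly hyperbolic horseshoes, \emph{Nonlinearity} 19 (2006).
\bibitem{LuY} C. Luo and D. Yang, Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms, arXiv:2602.04275.
\bibitem{NS} T. Nowicki and D. Sands, Non-uniform hyperbolicity and universal bounds for S-unimodal maps, \emph{Invent. Math.} 132 (1998).
\bibitem{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps, \emph{Invent. Math.} 151 (2003).
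\bibitem{RL} J. Rivera-Letelier, Asymptotic expansion of smooth interval maps, \emph{Ast\'erisque} 416 (2020).
\bibitem{WY} Q. Wang and L.-S. Young, Strange attractors with one direction of instability, \emph{Comm. Math. Phys.} 218 (2001).
\bibitem{Y} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
\end{thebibliography}

\end{document}
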